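\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\An}{\mathcal A_n}
\newcommand{\PP}{\mathbf P^1}
\newcommand{\Mb}{\overline M}
\newcommand{\ZP}{\mathsf Z_{\mathrm P}}
\newcommand{\ZG}{\mathsf Z_{\mathrm{GW}}}
\newcommand{\PhP}{\Phi_{\mathrm P}}
\newcommand{\PhG}{\Phi_{\mathrm{GW}}}
\newcommand{\hA}{\widehat A}
\newcommand{\hK}{\widehat{\mathsf K}}
\newcommand{\kk}{\mathbf k}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}

\title{$K$-theoretic Donaldson-Thomas theory of $\An\times C$\\ with tautological insertions}
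\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We lift the GW/DT correspondence for $\An\times\PP$ from cohomology to $K$-theory. The $K$-theoretic stable pairs theory of an $\An$-bundle over a curve of any genus, relative to any number of fibers, is identified with the Gromov-Witten theory of a log Calabi-Yau fivefold. Tautological bundles correspond to explicit descendents. For an arbitrary threefold, we show that the $K$-theoretic correspondence follows from the cohomological descendent correspondence. This proves it for Fano complete intersections.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\An$ be the minimal resolution of the surface singularity of type $A_n$, with the action of $(\CC^*)^2$ inherited from $\CC^2$. Maulik and Oblomkov \cite{MO} matched the Donaldson-Thomas and Gromov-Witten theories of $\An\times\PP$ relative to three fibers, provided one relative condition is the unit or a divisor on the Hilbert scheme of points. Pandharipande and Pixton \cite[Theorem 6]{PP}, working with stable pairs, removed this restriction.

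In this paper we show that these identities are the lowest order terms of a correspondence in $K$-theory. For sheaves, the virtual class is replaced by the symmetrized virtual structure sheaf of Nekrasov and Okounkov \cite{NO}, and divisors are replaced by tautological bundles. For maps, the threefold is replaced by a fivefold. We give a closed formula for the Gromov-Witten insertion which matches a tautological bundle. As in \cite{PP}, the sheaves are stable pairs throughout.

\subsection{Definitions}\label{defs}

Let $X$ be a nonsingular quasi-projective threefold and $D\subset X$ a nonsingular divisor, possibly empty. Let $T$ be a torus, possibly trivial, acting on the pair. We assume that $X^T$ and the $T$-fixed loci of the moduli spaces below are compact, and we integrate by residues. Fix equivariant line bundles with
$$L_4\otimes L_5=K_X(D).$$
An extra $\CC^*$ scales $L_4,L_5$ with weights $v,-v$. We write
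$$v=iu,\qquad \epsilon_4=c_1(L_4)+v,\qquad \epsilon_5=c_1(L_5)-v,\qquad d_\beta=c_1(X)\cdot\beta .$$
We also put $[x]=e^{x/2}-e^{-x/2}$ and $\hA(x)=x/[x]$, and extend $\hA$ to a multiplicative class.

Let $\FF$ be the universal sheaf over the space $P_\chi(X/D,\beta)$ of stable pairs, and let $\pi$ be the projection from the universal target. Set
$$T^{vir}=R\pi_*(\FF+\FF^\vee-\FF^\vee\otimes\FF),\qquad \mathcal T(V)=R\pi_*(\FF\otimes V)\quad\text{for }V\in K_T(X).$$
For an insertion $f$ and a relative condition $\vec\mu$, define
\begin{gather*}
\ZP(f\,|\,\vec\mu)_\beta=(-1)^{L_4\cdot\beta}(-q)^{-d_\beta/2}\sum_\chi q^\chi\int_{[P_\chi(X/D,\beta)]^{vir}}\mathsf A\cdot f\cdot\vec\mu,\\
\mathsf A=\hA(T^{vir})\exp\big(\tfrac12c_1(\mathcal T(L_4-L_5))\big).
\end{gather*}
When $D$ is empty and $f=\prod\ch\mathcal T(V_i)$, virtual Riemann-Roch \cite{FG} identifies the integral with the character of $R\Gamma(\widehat\OO^{vir}\otimes\bigotimes\mathcal T(V_i))$, where $\widehat\OO^{vir}$ is the sheaf of \cite{NO}. When $D$ is nonempty, we take the Riemann-Roch integral as the definition. No square roots of line bundles are then needed.

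The Gromov-Witten series of the total space of $L_4\oplus L_5$ is
$$\ZG(f\,|\,\vec\mu)_\beta=\sum_g\int_{[\Mb'_g(X/D,\beta)]^{vir}}\frac{f\cdot\vec\mu}{e(R\pi_*\varphi^*(L_4\oplus L_5))}.$$
Here $\varphi$ is the universal map, and domains may be disconnected but have no collapsed connected components. We expand the inverse Euler class as
\begin{equation}\label{euler}
(-1)^{L_4\cdot\beta}(-iu)^{d_\beta-D\cdot\beta}u^{2g-2}\exp\sum_{j\ge1}\frac{(j-1)!}{v^j}\ch_jR\pi_*\varphi^*\big((-1)^jL_4+L_5\big).
\end{equation}

Both series are graded by degree in the $T$-weights, with $q$ and $u$ of degree $0$. An equality $\ZP=\ZG$ has the following meaning. In each degree and curve class, the sum over $\chi$ is a rational function of $q$, and the two sides agree under $-q=e^{iu}$.

Finally, using Bernoulli numbers and polynomials, let
$$\Gamma_z(x)=\exp\Big(-\sum_{j\ge1}\frac{B_{2j}}{2j\,(2j+1)!}\,z^{2j}B_{2j+1}(1+x/z)\Big).$$
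Let $w_1,w_2,w_3$ be the Chern roots of $T_X$. To $V\in K_T(X)$ we attach the descendent
\begin{equation}\label{dictionary}
\mathsf D(V)=-\sum_{j\ge0}\tau_j\left(\ch(V)\td(X)\,\frac{\epsilon_5}{\epsilon_4^{j+1}}\,\frac{\Gamma_{\epsilon_4}(w_1+w_2+w_3)}{\Gamma_{\epsilon_4}(w_1)\Gamma_{\epsilon_4}(w_2)\Gamma_{\epsilon_4}(w_3)}\right).
\end{equation}

\subsection{GW/DT correspondence}

Let $C$ be a nonsingular projective curve with $k\ge0$ marked points $z_1,\dots,z_k$. Choose line bundles on $C$ with
$$M_1\otimes M_2\otimes M_4\otimes M_5=K_C(z_1+\dots+z_k).$$
Let $X\to C$ be the $\An$-bundle associated to $M_1\oplus M_2$, with $T=(\CC^*)^2$ acting along the fibers. Let $D$ be the union of the fibers over the $z_i$. We take $L_4=M_4$, and we take $L_5$ to be $M_5$ twisted by the character $K_{\An}$.

Fix equivariant lifts of the divisors $\omega_1,\dots,\omega_n$ dual to the exceptional curves. We sum both series over the classes $\beta$ of degree $m$ over $C$, with weight $\prod s_i^{\omega_i\cdot\beta}$. Relative conditions are cohomology-weighted partitions $\vec\mu$ of $m$, viewed on the sheaf side as the Nakajima basis.

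\begin{theorem}\label{main}
For all $n,m\ge0$, there are deformations
$$\vec\mu^{\,\mathrm P}=\vec\mu+\cdots,\qquad \vec\mu^{\,\mathrm{GW}}=(-iu)^{l(\mu)}\vec\mu+\cdots$$
of the basis of relative conditions by terms of higher degree, with the following property. For all $C$, $k$ and $M_i$ as above, and all classes $V_1,\dots,V_r\in K_T(X)$ pushed forward from fibers outside $D$,
$$\ZP\Big(\prod_{i=1}^r\ch\mathcal T(V_i)\,\Big|\,\vec\mu_1^{\,\mathrm P},\dots,\vec\mu_k^{\,\mathrm P}\Big)=\ZG\Big(\prod_{i=1}^r\mathsf D(V_i)\,\Big|\,\vec\mu_1^{\,\mathrm{GW}},\dots,\vec\mu_k^{\,\mathrm{GW}}\Big).$$
\end{theorem}

The two deformations are constructed from cap invariants in section \ref{cap}. Their coefficients are series in $s,q$ and in $s,u$ respectively. For $k=0$ they do not appear, and the statement is completely explicit.

For $X=\An\times\PP$, $k=3$ and $r=0$, the term of lowest degree is the correspondence of \cite[Theorem 1.1]{MO}, in the unrestricted form of \cite{PP}. The classes $\mathcal T(V_i)$ extend the tautological bundles of $\mathrm{Hilb}_m(\An)$, whose first Chern classes span the divisors. The case $n=0$ covers local curves of every genus.

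\subsection{Other threefolds}

The local identities behind Theorem \ref{main} are universal.

\begin{theorem}\label{general}
Let $D$ be empty, and suppose $X$ satisfies the cohomological descendent correspondence \eqref{desc}. Let $V_1,\dots,V_r\in K_T(X)$ satisfy $\ch(V_i)\ch(V_j)=0$ for $i\ne j$. Then for all $L_4,L_5$ and $\beta$,
$$\ZP\Big(\prod\ch\mathcal T(V_i)\Big)_\beta=\ZG\Big(\prod\mathsf D(V_i)\Big)_\beta .$$
In particular, this holds unconditionally for Fano complete intersections in projective space, and for toric threefolds with their full torus.
\end{theorem}

This includes cubic and quartic threefolds. The condition on the $V_i$ is empty for $r\le1$. When $T$ is trivial, it holds for any number of sheaves of dimension at most $1$. Arbitrary descendents also correspond, by the universal but less explicit rule \eqref{rule}.

Two questions are not settled here. For a general threefold, Theorem \ref{general} remains conditional on \eqref{desc}. Also, we do not lift to $K$-theory the rationality in $s_1,\dots,s_n$ proven in \cite{MO}.

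\subsection{Relation to earlier work}

In cohomology, the results of \cite{MO} have been extended to toric threefolds \cite{MOOP,PP}, threefolds with nef anticanonical class \cite{Pa}, and toric pairs \cite{MR}.

For empty $D$ and no insertions, the equality $\ZP=\ZG$ was conjectured by Brini and Schuler \cite{BS} when $X$ is Calabi-Yau. It is stated for general $X$ by Holmes and Schuler \cite[Conjecture A]{HS}. Both start from the membrane conjecture of \cite{NO}. Evidence for special torus actions, in limits, and in low degree can be found in \cite{BS,GPS,HS,Sc}. We do not know an earlier statement of the rule \eqref{dictionary}. Its shape is suggested by the interaction terms in \cite{NO}, which account for curves leaving $X$ in the direction of $L_4$.

\subsection{Overview}

In section \ref{univ} we write both theories as the Gromov-Witten theory of $X$ with a universal descendent insertion. The two insertions are then compared without computing either one. The key point, proven in section \ref{coni}, is that a universal insertion produces multiple polylogarithms on the resolved conifold unless it is a Hodge class. Hodge classes are detected by the degree one integrals of section \ref{prelim}. Section \ref{proofs} applies this argument twice, first without insertions and then to a tautological bundle. The main theorems follow in section \ref{last}.

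\section{Universal insertions}\label{univ}

Until section \ref{cap}, the divisor $D$ is empty.

\subsection{Notation}

Let $\mathsf B=\CC((u))[c_1,c_2,c_3,\ell]$, and let $\mathsf R$ be the graded completion of $\mathsf B[\tau_0,\tau_1,\dots]$, where
$$\deg c_i=i,\qquad\deg\ell=1,\qquad\deg\tau_j=j+2.$$
On $X$ we substitute $c_i=c_i(T_X)$ and $\ell=\frac12(c_1(L_4)-c_1(L_5))$. Thus
$$\epsilon_4=v+\ell-c_1/2,\qquad\epsilon_5=-v-\ell-c_1/2.$$
The descendent $\tau_j(\gamma)$ is $\psi^j\mathrm{ev}^*\gamma$ for maps and $\pi_*(\ch_{j+2}(\FF)\gamma)$ for pairs. For $f=P\,\tau_{j_1}\cdots\tau_{j_r}$ with $P\in\mathsf B$, let
$$f(\gamma)=(\tau_{j_1}\otimes\dots\otimes\tau_{j_r})(\Delta_*(P\gamma)),\qquad \int_Xf=f(1),$$
where $\Delta$ is the small diagonal of $X^r$. If $p$ is an isolated fixed point, with Euler class $e_p$, then $f\mapsto f(p)$ is multiplicative. For toric $X$ we have $\int_Xf=\sum_pf(p)/e_p$.

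We normalize the ordinary Gromov-Witten series of $X$ as
$$\langle f\rangle_\beta=(-1)^{L_4\cdot\beta}(-iu)^{d_\beta}\sum_gu^{2g-2}\int_{[\Mb'_g(X,\beta)]^{vir}}f .$$

\subsection{Kernels}

Introduce variables $x_j$ of degree $1-j$ for $j\geq0$. The \emph{excess} of a monomial is its degree minus $3$. A \emph{kernel} is a series $\Phi(x,\tau)\in\mathsf R[[x]]$ whose terms have nonnegative excess, and positive excess if they do not involve $x$. In $\int_X\Phi$, the $x_j$ stand for general points $\gamma_j$ of the superspace $H_T^*(X)$.

Let $G(x,\partial)$ be a series over $\mathsf B$ in the $x_j$ and in variables $\partial_j$ of degree $j+2$. We form a differential operator $\int_XG$ by the same rule. Here $\partial_j(\gamma)$ differentiates $\gamma_j$ in the direction $\gamma$, and derivatives are placed on the right.

\begin{lemma}\label{wick}
There is a series $\Phi'$, depending on $G$ and $\Phi$ but not on $X$, such that
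$$\exp\Big(\int_XG\Big)\exp\Big(\int_X\Phi\Big)=\exp\Big(\int_X\Phi'\Big).$$
It is a sum over connected graphs, and the excess of a graph is the sum of the excesses of its vertices.
\end{lemma}

\begin{proof}
By Wick's theorem, the logarithm of the left side is a sum over connected graphs. The vertices are monomials of $G$ and $\Phi$, and each edge cancels a $\partial_j$ against an $x_j$. A graph is evaluated in the localized Frobenius algebra $H_T^*(X)$, with one diagonal for each edge. Contracting an edge between distinct vertices multiplies their labels, while a loop contributes $\Delta^*\Delta_*1=c_3$. So a graph with first Betti number $b$ contributes $\int_X$ of $c_3^b$ times the product of the remaining factors, with a coefficient independent of $X$.
\end{proof}

We use the lemma in two situations. In the first, $G$ has positive excess and is either quadratic or independent of $x$. In the second, $G$ is independent of $x$ and lies in the ideal of a further set of formal variables. In both, finitely many graphs contribute to each monomial.

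\subsection{The two theories}

The matrix $\widetilde{\mathsf K}$ of \cite{PP} can be written as a kernel
$$\mathsf K=\sum_{\alpha,\widehat\alpha}\frac{\widetilde{\mathsf K}_{\alpha,\widehat\alpha}}{|\mathrm{Aut}\,\alpha|}\prod x_{\alpha_i-1}\prod\tau_{\widehat\alpha_i-1}.$$
The sum is over nonempty partitions, and all terms have excess $0$. We say that $X$ satisfies the \emph{descendent correspondence} if its stable pairs descendent series are rational in $q$ and
\begin{equation}\label{desc}
(-1)^{L_4\cdot\beta}(-q)^{-d_\beta/2}\sum_\chi q^\chi\int_{[P_\chi(X,\beta)]^{vir}}e^{\sum\tau_j(\gamma_j)}=\Big\langle\exp\int_X\mathsf K\Big\rangle_\beta .
\end{equation}
This is Conjecture 2 of \cite{PP}, with odd classes allowed. It holds equivariantly for quasi-projective toric threefolds by \cite[Theorem 7]{PP}. It holds for Fano complete intersections by a theorem of Oberdieck \cite{Ob}.

Let $\mathsf f=\sum\tau_j$ and $\bar{\mathsf f}=\sum(-1)^j\tau_j$. By Grothendieck-Riemann-Roch,
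\begin{equation}\label{grr}
\ch\mathcal T(V)=\mathsf f(\ch(V)\td(X)),\qquad \ch T^{vir}=(\mathsf f+\bar{\mathsf f}-\mathsf f\bar{\mathsf f})(\td(X)).
\end{equation}
Hence $\log\mathsf A=\int_X\mathsf a(\tau)$ for a universal $\mathsf a\in\mathsf R$ of positive excess, with $\mathsf a(0)=0$. Apply $\exp\int_X\mathsf a(\partial)$ to \eqref{desc}. Lemma \ref{wick} gives a universal kernel $\PhP$ such that
\begin{equation}\label{kerP}
\ZP\big(e^{\sum\tau_j(\gamma_j)}\big)=\Big\langle\exp\int_X\PhP\Big\rangle
\end{equation}
whenever \eqref{desc} holds. The part of $\PhP$ of excess $0$ is $\mathsf K$, and $\PhP(x,0)=0$.

On the other side we use quantum Riemann-Roch \cite[Theorem 1]{CG}, whose proof on the universal curve is equivariant. Twist the total descendent potential of $X$ by $\exp\sum_{j\ge1}a_j\ch_j(R\pi_*\varphi^*L)$. Up to a constant factor, the result is obtained from the untwisted potential by applying exponentials of the quantized quadratic Hamiltonians
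$$a_{2r-1+j}\,\frac{B_{2r}}{(2r)!}\,\ch_j(L)\,z^{2r-1},$$
and rescaling the dilaton-shifted variables by $\exp(\frac12\sum a_j\ch_j(L))$. Each of these operations has the form $\exp\int_XG$ with $G$ universal and of positive excess.

Apply this to \eqref{euler}. The total potential also counts collapsed components. They contribute a factor $\exp\int_XF(x)$, where $F$ is a universal series of triple Hodge integrals. Let $\Phi'$ be the transform of $F(x)+\sum x_j\tau_j$ given by Lemma \ref{wick}. We remove the collapsed components by putting $\PhG=\Phi'(x,\tau)-\Phi'(x,0)$. Then for every $X$,
\begin{equation}\label{kerG}
\ZG\big(e^{\sum\tau_j(\gamma_j)}\big)=\Big\langle\exp\int_X\PhG\Big\rangle .
\end{equation}
The part of $\PhG$ of excess $0$ is $\sum x_j\tau_j$.

\subsection{Operator formulas}

\begin{theorem}\label{vac}
We have $\PhP(0,\tau)=\PhG(0,\tau)$.
\end{theorem}

Granting this, we construct a kernel $\hK(x',\tau)$ in a second set of variables $x'$, vanishing at $x'=0$. Apply Lemma \ref{wick} to $G=\hK(x',\partial)$ and $\Phi=\PhG$, and set $x=0$. The result is
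$$\PhG(0,\tau)+\hK(x',\tau)+\cdots,$$
where every omitted graph contains both a vertex of $\hK$ and a vertex of $\PhG$ of positive excess. By induction on the excess, there is a unique $\hK$ for which this equals $\PhP(x',\tau)$. Its part of excess $0$ is $\mathsf K$, and it vanishes at $\tau=0$. By \eqref{kerP} and \eqref{kerG},
\begin{equation}\label{rule}
\ZP\big(e^{\sum\tau_j(\gamma_j)}\big)=\ZG\Big(\exp\int_X\hK\Big)
\end{equation}
for every $X$ satisfying \eqref{desc}.

Let $\hK_j\in\mathsf R$ be the coefficient of $x'_j$ in $\hK$. Put
$$\mathsf d=-\frac{\Gamma_{\epsilon_4}(c_1)}{\prod_i\Gamma_{\epsilon_4}(w_i)}\sum_{j\ge0}\frac{\epsilon_5}{\epsilon_4^{j+1}}\tau_j=\tau_0+\frac{\tau_1+c_1\tau_0}{iu}+\cdots\in\mathsf R,$$
and define $\bar{\mathsf d}$ by exchanging $\epsilon_4$ and $\epsilon_5$.

\begin{theorem}\label{taut}
We have $\sum_j\hK_j=\mathsf d$ and $\sum_j(-1)^j\hK_j=\bar{\mathsf d}$.
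\end{theorem}

The proofs of these two theorems use only rank $2$ bundles over $\PP$, which are toric. We enlarge their torus by a factor which acts trivially on $X$ and with opposite weights on $L_4,L_5$. This makes $\ell$ an independent variable.

\section{Geometric preliminaries}\label{prelim}

\subsection{Degree one invariants}\label{degone}

Let $X$ be the total space of $N_1\oplus N_2$ over $\PP$, and let $\beta=[\PP]$. Put $N=N_1\oplus N_2\oplus L_4\oplus L_5$, with $\pm v$ included in the weights. Let $d\in\mathbb Z^4$ be its vector of degrees, so that $\sum d_i=-2$. At the fixed point $p_0$, let $w$ be the tangent weight of $\PP$ and $\mathbf n$ the vector of weights of $N$. Then $w+\sum n_i=0$. The weights at $p_\infty$ are $-w$ and $\mathbf n-wd$.

Write $\Lambda(x)=x^g-\lambda_1x^{g-1}+\dots\pm\lambda_g$. Virtual localization gives
\begin{equation}\label{gwone}
\ZG(1)_\beta=\frac{\mathsf V(w;\mathbf n)\,\mathsf V(-w;\mathbf n-wd)}{e(R\Gamma(N))},\qquad \mathsf V(w;\mathbf n)=1+\sum_{g\ge1}\int_{\Mb_{g,1}}\frac{\Lambda(w)\prod_i\Lambda(n_i)}{w(w-\psi)} .
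\end{equation}
Suppose $x+y+z=0$. Mumford's relation $\Lambda(a)\Lambda(-a)=(-a^2)^g$ and the two-partition formula of \cite{LLZ}, for the pairs $((1),\emptyset)$ and $((1),(1))$, give
\begin{equation}\label{mv}
\mathsf V(x;a,-a,y,z)=\hA(a),\qquad \int_{\Mb_{g,2}}\frac{\Lambda(x)\Lambda(y)\Lambda(z)}{(x-\psi_1)(y-\psi_2)}=0\quad(g>0).
\end{equation}

The next calculation is the basic example of \cite{NO}. We repeat it to fix conventions.

\begin{lemma}\label{ptone}
$\ZP(1)_\beta=\hA(R\Gamma(N))/e(R\Gamma(N))$.
\end{lemma}

\begin{proof}
The fixed pairs are $\OO\to\OO_{\PP}(r_0p_0+r_\infty p_\infty)$. The virtual tangent space is $R\Gamma(N_1\oplus N_2)$ plus, for each fixed point, the character $\sum_{j=1}^r(e^{jw}-e^{c_1-jw})$ in the weights at that point. By the $q$-binomial theorem, a fixed point contributes
\begin{equation}\label{ptvertex}
\sum_{r\ge0}(qe^\ell)^r\prod_{j=1}^r\frac{[c_1-jw]}{[jw]}=\mathrm{Sym}^\bullet\Big(\frac{e^{\epsilon_4}}{1-e^{-w}}+\frac{e^{-\epsilon_5}}{1-e^{w}}\Big).
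\end{equation}
The product over both points is $\mathrm{Sym}^\bullet(R\Gamma(L_4)+R\Gamma(L_5)^\vee)$. The pair with $r_0=r_\infty=0$ contributes $(\hA/e)(R\Gamma(N_1\oplus N_2))$ times
$$(-1)^{\operatorname{rk}R\Gamma(L_4)}\det(R\Gamma(L_4)-R\Gamma(L_5))^{1/2}.$$
Multiplying these gives the claim.
\end{proof}

\subsection{Hodge insertions}

Let $\eta_j=\sum_{g\ge1}u^{2g-2}\int_{\Mb_{g,1}}\psi^j\Lambda(w_1)\Lambda(w_2)\Lambda(w_3)\in\mathsf B$, and define
$$\mathsf h_j=\tau_{2j}+\frac{u^2}2\sum_{r+s=2j-2}(-1)^r(\tau_r+2\eta_r)\tau_s\in\mathsf R\qquad(j\ge0).$$
Let $\mathbb E$ be the Hodge bundle. Mumford's formula for stable maps \cite{FP} and the string equation give
\begin{equation}\label{mumford}
\Big\langle\int_X\mathsf h_j\Big\rangle=\frac{(2j)!}{B_{2j}}\langle\ch_{2j-1}\mathbb E\rangle\quad(j\ge1),\qquad\Big\langle\int_X\mathsf h_0\Big\rangle=0.
\end{equation}
The terms with $\eta_r$ come from nodes which cut off a collapsed curve.

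In the setting of section \ref{degone}, localization shows that
$$\langle f(p)\rangle_\beta=\nu(f)\,\langle1\rangle_\beta\qquad(f\in\mathsf R),$$
where $\nu(f)$ depends only on $\ell$ and the tangent weights $(w;a,b)$ at $p$. The divisor equation gives $\nu(\mathsf h_0)=ab$.

\begin{lemma}\label{detect}
For $b=-a$, the function $\nu(\mathsf h_j)/ab$ is a polynomial in $a$ of degree exactly $2j$.
\end{lemma}

\begin{proof}
Take $X=\PP\times\CC^2$. By Mumford's relation, we are computing equivariant invariants of $\PP$ with genus parameter $\hbar=-a^2u^2$. So $\nu(\mathsf h_j)/ab$ is a polynomial in $\hbar$ and $w$, homogeneous of degree $2j$ in $a,w$. To find the coefficient of $\hbar^j$, set $w=0$.

Let $\mathcal S(z)=[z]/z=\sum\sigma_rz^r$. The stationary invariants of $\PP$ in degree one are $\langle\prod\tau_{r_i}(\mathrm{pt})\rangle=\prod\sigma_{r_i}$. The one-point invariants of degree zero and positive genus have generating series $1/\mathcal S-1$. See \cite{OP} for both formulas. The coefficient of $\hbar^j$ is therefore that of $z^{2j}$ in
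$$\mathcal S+\tfrac12z^2\mathcal S^2+(1/\mathcal S-1)\mathcal S=\cosh z,$$
which is nonzero.
\end{proof}

\section{The resolved conifold}\label{coni}

In this section $X$ is the total space of $\OO(-1)^{\oplus2}$ over $\PP$, and $L_4,L_5$ are characters. The tangent weights at $p_0$ and $p_\infty$ are
$$(w,a,b),\qquad(-w,a',b')=(-w,a+w,b+w).$$
Both triples have sum $c=w+a+b$. Let $H=c_1(\OO(1))$, with weights $H_0=0$ and $H_\infty=-w$. We sum over degrees with weight $Q^d$, and put
$$\theta=Q\frac{\partial}{\partial Q},\qquad\kk=\CC(w,a,b,\ell),\qquad\lla f\rra=\langle f\rangle/\langle1\rangle .$$
Expand a series by degree in the $T$-weights and then in powers of $u$. We call the series \emph{algebraic} if each coefficient, an element of $\kk[[Q]]$, is algebraic over $\kk(Q)$. This property is preserved by $\theta$.

\subsection{Genus zero}

We recall some standard facts from \cite{G1,G2}. Define $\mathsf S(z)$ by
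$$(\mathsf S(z)\gamma,\xi)=(\gamma,\xi)+\sum_{d>0}Q^d\int_{[\Mb_{0,2}(X,d)]^{vir}}\frac{\mathrm{ev}_1^*\gamma\cdot\mathrm{ev}_2^*\xi}{z-\psi_1}.$$
For classes $\xi,\bar\xi$ depending on $Q$, we have
\begin{gather}
(H_p+z\theta)(\mathsf S(z)p,\xi)=(\mathsf S(z)p,(H\star{}+z\theta)\xi),\label{qde}\\
\sum_p\frac{(\mathsf S(-z)p,\bar\xi)\,(\mathsf S(z)p,\xi)}{e_p}=(\bar\xi,\xi).\label{unit}
\end{gather}
Write $J_p(z)=(\mathsf S(z)p,1)=1+\sum_{j\ge0}J_{p,j}z^{-j-2}$. Then $J_{p,j}$ is the genus zero one-point series of $\tau_j(p)$. By the mirror theorem, the two functions $Q^{H_p/z}J_p$ solve the hypergeometric equation
\begin{equation}\label{hyp}
z\theta(z\theta+w)Y=Q(z\theta-a)(z\theta-b)Y .
\end{equation}

\subsection{Hodge integrals are algebraic}

\begin{lemma}\label{alg}
Let $\Omega_{g,r}$ be the Gromov-Witten classes of $X$ on $\Mb_{g,r}$, summed over $d\ge0$. Their integrals against monomials in the $\psi$ and $\lambda$ classes of $\Mb_{g,r}$ are algebraic.
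\end{lemma}

\begin{proof}
The theory is semisimple. By \cite{G2,Te}, each such integral is a polynomial in the coefficients of the $R$-matrix, the normalized idempotents, and the inverse norms of the idempotents. These are read off from the formal solutions $e^{U/z}(r_0+r_1z+\cdots)$ of $z\theta Y=H\star Y$. For a given eigenvalue $\theta U$, such a solution is unique up to a factor independent of $Q$. It therefore suffices to find one solution with algebraic $r_i$ for each eigenvalue.

In the basis $1,H$, the system is equivalent to \eqref{hyp}. That equation is solved by Euler's integral
$$\int\big(t^{-b}(1-t)^{w+b}(1-Qt)^{a}\big)^{1/z}\frac{dt}t .$$
The critical points of the phase are the two simple roots of
$$b+(w+(a-b)Q)t-(w+a)Qt^2=0.$$
They give the two distinct values $\theta U=-aQt/(1-Qt)$. The formal stationary phase expansions at these points are the required solutions.
\end{proof}

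By the divisor equation, $\theta$ of an unpointed Hodge integral of genus $g\ge1$ is also algebraic. In particular, \eqref{mumford} shows that $\theta\lla\int_X\mathsf h_j\rra$ is algebraic.

\subsection{Descendents are transcendental}

For variables $y_0,y_1,\dots$, let
$$\mathsf q_j(y)=y_{2j}+\frac12\sum_{r+s=2j-2}(-1)^ry_ry_s .$$
Let $\Sigma$ be the set of pairs of sequences $(y,y')$ in $\kk$ satisfying
\begin{equation}\label{quadrics}
\mathsf q_j(y)/e_0+\mathsf q_j(y')/e_\infty=0\qquad(j\ge0).
\end{equation}
All the $y_j$, together with the $y'_j$ for odd $j$, are free coordinates on $\Sigma$. By \eqref{unit}, the series $y_j=J_{0,j}$ and $y'_j=J_{\infty,j}$ satisfy \eqref{quadrics}.

\begin{lemma}\label{indep}
Let $P\in\kk[y,y']$. If $\theta P(J_{0,\bullet},J_{\infty,\bullet})$ is algebraic, then $P$ is constant on $\Sigma$.
\end{lemma}

\begin{proof}
Let $\mathsf L=\sum_{\mathsf w}\Li_{\mathsf w}(Q)\,\mathsf w$, summed over words in $X_0,X_1$, be the solution of
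$$\theta\mathsf L=\Big(X_0+\frac Q{1-Q}X_1\Big)\mathsf L,\qquad\mathsf L\sim Q^{X_0}\quad(Q\to0).$$
The multiple polylogarithms $\Li_{\mathsf w}$ are linearly independent over $\kk(Q)$, and their $\kk$-span $\mathsf{Sh}$ is the shuffle algebra \cite[\S5]{Br}. This algebra is a polynomial ring. Every Lie series $\lambda(X_0,X_1)$ defines a homomorphism $\mathsf{Sh}\to\kk$ sending $\mathsf L$ to $e^\lambda$; see \cite{Re} for both facts. Put
$$A_0=\begin{pmatrix}0&0\\0&-w\end{pmatrix},\qquad A_1=\frac1w\begin{pmatrix}ab&a'b'\\-ab&-a'b'\end{pmatrix},\qquad\mathbf 1=(1,1).$$
Since $a'b'=ab+wc$, we have
$$\mathbf 1A_1=0,\qquad\mathbf 1A_0^2=-w\,\mathbf 1A_0,\qquad\mathbf 1A_0A_1=ab\,\mathbf 1-c\,\mathbf 1A_0 .$$
It follows that $\mathbf 1\cdot\mathsf L(A_0/z,A_1/z)$ solves \eqref{hyp}. Comparing behavior at $Q=0$ gives
$$(J_0,\ Q^{-w/z}J_\infty)=\mathbf 1\cdot\mathsf L(A_0/z,A_1/z).$$

Thus $\phi=P(J_{0,\bullet},J_{\infty,\bullet})$ lies in $\mathsf{Sh}$. We have $\theta\phi=\phi_0+\frac Q{1-Q}\phi_1$, where $\phi_i\in\mathsf{Sh}$ is obtained by deleting an initial letter $X_i$. An algebraic element of the polynomial ring $\kk(Q)\otimes\mathsf{Sh}$ lies in $\kk(Q)$. So $\phi_0$ and $\phi_1$ are constants, and $\phi$ involves only words of length at most $1$.

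Now take $\lambda=\lambda_2+\lambda_3+\cdots$ with no linear term. The associated homomorphism kills the words of length $1$, including $\log Q$. Hence its value on $\phi$ is independent of $\lambda$. It sends $(J_0,J_\infty)$ to $\mathbf 1\cdot e^{\lambda(A_0/z,A_1/z)}$, whose coefficients form a point of $\Sigma$. It remains to see that every point of $\Sigma$ occurs.

The coefficient of $z^{-j}$ is $\mathbf 1\lambda_j(A_0,A_1)$ plus terms involving $\lambda_2,\dots,\lambda_{j-1}$. For $B=[A_0,A_1]$ we compute $\mathrm{ad}(A_0)^2B=w^2B$ and
$$\mathbf 1B=(ab,a'b'),\qquad\mathbf 1[A_0,B]=w(-ab,a'b'),\qquad\mathbf 1[A_1,B]=c(ab,a'b').$$
So we can prescribe the first component of this coefficient for even $j\ge2$, and both components for odd $j\ge3$. These are the free coordinates on $\Sigma$.
\end{proof}

\begin{prop}\label{rigid}
Let $f\in\mathsf R$ be homogeneous and vanish at $\tau=0$. If $\theta\lla\int_Xf\rra$ is algebraic, then
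$$f=\sum_jb_j\mathsf h_j,\qquad b_j\in\CC((u))[c_1,\ell].$$
\end{prop}

\begin{proof}
Put $y_j=u^2\tau_j$. In these variables, let $f_0\in\CC[c_1,c_2,c_3,\ell,y]$ be the coefficient of the lowest power of $u$ in $f$. A connected correlator with $r$ insertions $y_j(p)$ is $O(u^{2r-2})$. Hence, as $u\to0$, the expectation of a monomial in the $y_j(p)$ tends to the same monomial in the $J_{p,j}$. By Lemma \ref{indep},
$$\frac{f_0(w,a,b;y)}{e_0}+\frac{f_0(-w,a',b';y')}{e_\infty}$$
is constant on $\Sigma$. The constant is $0$, its value at the origin.

Use the $\mathsf q_j$ and the odd $y_j$ as coordinates. The odd variables in the two summands are independent, so $f_0$ depends only on the $\mathsf q_j$. Let $P$ be the coefficient of a monomial of degree $r\ge1$ in the $\mathsf q_j$. By \eqref{quadrics}, the symmetric polynomial $c_3^{r-1}P$ is multiplied by $(-1)^{r-1}$ under
$$(w_1,w_2,w_3)\mapsto(-w_1,\ c_1-w_2,\ c_1-w_3).$$
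The same holds with the indices $1$ and $2$ exchanged. The composite of these two maps is translation by $(c_1,-c_1,0)$. So $c_3^{r-1}P$ is constant in the direction $(1,-1,0)$, and by symmetry it depends only on $c_1$ and $\ell$. If $P\neq0$, this forces $r=1$.

Thus $f_0=\sum b_j^0(c_1,\ell)\mathsf q_j$. Now $u^2\mathsf h_j=\mathsf q_j+O(u^2)$, and each $b_j^0\mathsf h_j$ satisfies the hypothesis of the proposition. We may therefore subtract a combination of the $\mathsf h_j$ from $f$ and raise its order in $u$. Repeating this proves the claim.
\end{proof}

\section{Proofs of Theorems \ref{vac} and \ref{taut}}\label{proofs}

\subsection{Proof of Theorem \ref{vac}}

Suppose the theorem fails, and let $f$ be the lowest homogeneous part of $\PhP(0,\tau)-\PhG(0,\tau)$. For toric $X$, equations \eqref{kerP} and \eqref{kerG} give
\begin{equation}\label{lowest}
\ZP(1)-\ZG(1)=\Big\langle\int_Xf\Big\rangle+\text{terms of higher degree}.
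\end{equation}

On the conifold, the $K$-theoretic series is known \cite{KOO}:
$$\log\ZP(1)=\sum_{d\ge1}\frac{Q^d}{d\,[d\epsilon_4][d\epsilon_5]} .$$
This is $\Li_3(Q)/\epsilon_4\epsilon_5$ plus multiples of $\Li_{3-2g}(Q)$ with $g\ge1$, and each $\theta\Li_{3-2g}$ is rational. The genus zero part of $\log\ZG(1)$ is also $\Li_3(Q)/\epsilon_4\epsilon_5$, by the Aspinwall-Morrison formula. Its parts of positive genus are Hodge integrals. By Lemma \ref{alg}, $\theta(\log\ZP(1)-\log\ZG(1))$ is algebraic. By \eqref{lowest}, so is $\theta\lla\int_Xf\rra$. Proposition \ref{rigid} gives
$$f=\sum_jb_j(c_1,\ell)\,\mathsf h_j .$$

Next take the geometry of section \ref{degone} with degrees $(r,-1-r,s,-1-s)$, where $r,s\ge0$. Specialize the weights of $N_1,N_2$ at $p_0$ to $a,-a$. Then $c_1=w$ at $p_0$ and $c_1=0$ at $p_\infty$. In particular, the weights of $L_4,L_5$ at $p_\infty$ are opposite, say $\pm\epsilon$.

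The weights of $R\Gamma(N)$ are nonzero. They cancel in pairs up to sign, except for $a$ and $\epsilon$. So $\hA(R\Gamma(N))=\hA(a)\hA(\epsilon)$. By \eqref{gwone}, \eqref{mv} and Lemma \ref{ptone}, we have $\ZP(1)_\beta=\ZG(1)_\beta$ in this geometry.

Let $\phi(a,\ell)$ and $\phi'(a,\ell)$ be the values of $\nu(f)/c_3$ at the weights $(w;a,-a)$ and $(-w;a,w-a)$. Equation \eqref{lowest} now says
$$\phi(a,\ell)+\phi'\big(a-rw,\ \ell-(s+\tfrac12)w\big)=0\qquad\text{for all }r,s\ge0.$$
The coefficients of $\phi'$ in $u$ are rational functions, periodic in $a$ and in $\ell$. Hence $\phi=-\phi'$ is independent of $a$ and $\ell$. By Lemma \ref{detect}, $b_j=0$ for $j\ge1$. Then $\phi=b_0(w,\ell)/w$ and $\phi'=-b_0(0,\ell)/w$. So $b_0$ is independent of both $\ell$ and $c_1$. As it has positive degree, $b_0=0$. Thus $f=0$, a contradiction. \qed

\subsection{Evaluation of the vertex}

The difference and reflection formulas for Bernoulli polynomials give
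\begin{equation}\label{gamma}
\Gamma_z(x)=\hA(x)\Gamma_z(x-z),\qquad\Gamma_z(x)\Gamma_z(-x-z)=1,\qquad\Gamma_z(x)\Gamma_{-z}(x)=\hA(x).
\end{equation}
We can now evaluate $\mathsf V$. Quintuple Hodge integrals of this kind are studied in \cite{GPS}.

\begin{prop}\label{vertex}
If $w+\sum n_i=0$, then $\mathsf V(w;\mathbf n)=\prod_i\Gamma_w(n_i)$.
\end{prop}

\begin{proof}
Theorem \ref{vac}, equation \eqref{gwone} and Lemma \ref{ptone} give
$$\mathsf V(w;\mathbf n)\,\mathsf V(-w;\mathbf n-wd)=\hA(R\Gamma(N)).$$
For $i\neq j$, replace $(n_i,d_i)$ by $(n_i+w,d_i+1)$ and $(n_j,d_j)$ by $(n_j-w,d_j-1)$. The second factor on the left is unchanged. The right side is multiplied by $\hA(n_i+w)/\hA(n_j)$. By \eqref{gamma}, the ratio $\mathsf V(w;\mathbf n)/\prod\Gamma_w(n_i)$ is invariant under these translations. Its homogeneous parts are polynomial in $\mathbf n$, so it depends only on $w$. It equals $1$ by \eqref{mv} and \eqref{gamma}.
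\end{proof}

In particular, we can rewrite $\mathsf d$ as
\begin{equation}\label{dV}
\mathsf d=-\frac{\epsilon_5}{\mathsf V_4}\sum_j\frac{\tau_j}{\epsilon_4^{j+1}},\qquad\mathsf V_4=\mathsf V(\epsilon_4;w_1,w_2,w_3,\epsilon_5)=\frac{\prod_i\Gamma_{\epsilon_4}(w_i)}{\Gamma_{\epsilon_4}(c_1)} .
\end{equation}

\subsection{A bilinear identity}

We return to the conifold. Let $z=v+\ell_0$, with $\ell_0$ an independent weight. Define
\begin{align*}
\Psi_p(Q)&=\ZP(1-\mathsf f(p))/\ZP(1)&&\text{at }(\epsilon_4,\epsilon_5)=(z,-z-c),\\
\bar\Psi_p(Q)&=\ZP(1-\bar{\mathsf f}(p))/\ZP(1)&&\text{at }(\epsilon_4,\epsilon_5)=(z-c,-z).
\end{align*}
For $\delta\in\{0,1\}$, put
$$\mathsf W_\delta^{\mathrm P}=\sum_p\frac{e^{\delta H_p}\,\bar\Psi_p(Q)\,\Psi_p(Qe^{\delta z})}{[w_1][w_2][w_3]},$$
where the $w_i$ are the tangent weights at $p$. Define $\mathsf W_\delta^{\mathrm{GW}}$ in the same way, with $\ZG,\mathsf d,\bar{\mathsf d}$ in place of $\ZP,\mathsf f,\bar{\mathsf f}$.

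\begin{lemma}\label{bilP}
$\mathsf W_\delta^{\mathrm P}$ is independent of $Q$.
\end{lemma}

\begin{proof}
We apply the rigidity principle of \cite{NO} to a framing parameter, as is done for points in \cite{FMR}. Let $\mathcal E=\OO\oplus\OO(\delta)$. Let $M$ parametrize maps $\mathcal E\to F$ with zero-dimensional cokernel, where $F$ is pure of dimension $1$ with degree $d$ and Euler characteristic $\chi$.

The tilting bundle $\OO\oplus\OO(1)$ identifies $M$ with the space of stable framed modules over the conifold quiver with potential, in the stable pairs chamber \cite[\S2]{NN}. There is one framing arrow for each summand of $\mathcal E$. The argument in \cite{NN} is written for one arrow and applies equally to two: stability says that nonzero submodules have positive degree, and that quotients which kill the framing have nonpositive degree.

Thus $M$ is a critical locus in a smooth variety. It is projective, since $F$ is supported on $\PP$. Its obstruction theory is symmetric up to the character $\kappa=e^c$, and its virtual tangent space is
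$$R\mathrm{Hom}(\mathcal E,F)+R\mathrm{Hom}(F,\mathcal E)-R\mathrm{Hom}(F,F).$$

Let $\CC^*$ scale the second summand of $\mathcal E$ by a character $\rho$. The fixed loci are the products $P_{\chi_1}(X,d_1)\times P_{\chi_2}(X,d_2)$, where $F=F_1\oplus F_2(\delta)$. Here $d=d_1+d_2$ and $\chi=\chi_1+\chi_2+\delta d_2$. The virtual normal bundle is $\rho\,\mathcal N-\kappa\rho^{-1}\mathcal N^\vee$, with
$$\ch\mathcal N=\kappa^{1/2}\sum_p\frac{e^{\delta H_p}\big(1-(1-\bar{\mathsf f}_1(p))(1-\mathsf f_2(p))\big)}{[w_1][w_2][w_3]},\qquad\operatorname{rk}\mathcal N=\chi_2-\chi_1+\delta d .$$
The subscripts on $\mathsf f$ refer to the two factors. In the localization formula for $R\Gamma(M,\widehat\OO^{vir})$, the normal bundle contributes a factor which is bounded at $\rho=0$ and at $\rho=\infty$. Its expansion at $\rho=0$ is
$$(-\kappa^{1/2})^{\operatorname{rk}\mathcal N}\big(1+(1-\kappa^{-1})\rho\,\mathcal N+\cdots\big).$$
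As $M$ is projective, the total is a Laurent polynomial in $\rho$. Being bounded, it is constant, so the coefficient of $\rho$ vanishes.

Sum these relations over $\chi$ and $d$ with weight $e^{z\chi}Q^d(-\kappa^{-1/2})^{\delta d}$. A fixed locus then has weight
$$(-e^{z-c/2})^{\chi_1}Q^{d_1}\cdot(-e^{z+c/2})^{\chi_2}(Qe^{\delta z})^{d_2}.$$
These are the weights defining $\bar\Psi_p(Q)$ and $\Psi_p(Qe^{\delta z})$. After dividing by the two partition functions, we obtain $\mathsf W_\delta^{\mathrm P}=\sum_pe^{\delta H_p}/([w_1][w_2][w_3])$.
\end{proof}

\begin{lemma}\label{bilG}
$\mathsf W_\delta^{\mathrm{GW}}$ is algebraic.
\end{lemma}

\begin{proof}
At $(\epsilon_4,\epsilon_5)=(z,-z-c)$, define a class $\xi$ by
$$(\gamma,\xi)=(\gamma,1)+\sum_{g\ge1}\int_{\Mb_{g,1}}\Omega_{g,1}(\gamma)\frac{\Lambda(\epsilon_4)\Lambda(\epsilon_5)}{z(z-\psi)} .$$
It is algebraic by Lemma \ref{alg}. The comparison of descendents with ancestors \cite{G2} replaces $p/(z-\psi)$ on the space of maps by $\mathsf S(z)p/(z-\psi)$ on $\Mb_{g,1}$. The terms of degree zero in $(\mathsf S(z)p,\xi)$ sum to $\mathsf V_4$. So \eqref{dV} gives
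$$\ZG(1-\mathsf d(p))/\ZG(1)=(\mathsf S(z)p,\xi)/\mathsf V_4 .$$
The same holds for $\bar{\mathsf d}$, with $-z$ in place of $z$ and an algebraic class $\bar\xi$. By \eqref{gamma}, the product of the two vertex factors is $\prod\hA(w_i)/\hA(c)$. Using \eqref{qde} and \eqref{unit}, we find
$$\mathsf W^{\mathrm{GW}}_\delta=\hA(c)\sum_p\frac{(\mathsf S(-z)p,\bar\xi)\cdot e^{\delta(H_p+z\theta)}(\mathsf S(z)p,\xi)}{e_p}=\hA(c)\,\big(\bar\xi,\ e^{\delta(H\star{}+z\theta)}\xi\big).$$
The right side is algebraic.
\end{proof}

\subsection{Proof of Theorem \ref{taut}}

Suppose the theorem fails. Let $f$ and $\bar f$ be the parts of $\sum\hK_j-\mathsf d$ and $\sum(-1)^j\hK_j-\bar{\mathsf d}$ in the lowest degree in which one of them is nonzero. On the conifold, let $\phi=\lla\int_Xf\rra$ with $\ell=\ell_0+c/2$, and let $\bar\phi=\lla\int_X\bar f\rra$ with $\ell=\ell_0-c/2$. By \eqref{rule},
$$\mathsf W^{\mathrm{GW}}_\delta-\mathsf W^{\mathrm P}_\delta=e^{\delta v\theta}\phi+\bar\phi+\text{terms of higher degree}.$$
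By Lemmas \ref{bilP} and \ref{bilG}, both $\phi+\bar\phi$ and $(e^{v\theta}-1)\phi$ are algebraic. Applying the power series $v\theta/(e^{v\theta}-1)$ to the second shows that $\theta\phi$ is algebraic. Hence so is $\theta\bar\phi$. By Proposition \ref{rigid}, $f$ and $\bar f$ are combinations of the $\mathsf h_j$ over $\CC((u))[c_1,\ell]$.

Now take $X=\PP\times\CC^2$ in degree one, with weights $(w;a,-a)$ at $p_0$. Here $c_1=w$, so only $r=0$ contributes to \eqref{ptvertex}. Therefore
$$\frac{\ZP(\mathsf f(p_0))}{\ZP(1)}=(1-e^{-a})(1-e^{a})=-[a]^2 .$$
On the other side we have $w+\epsilon_4+\epsilon_5=0$. By \eqref{mv}, only genus zero contributes to the two-pointed vertex at $p_0$. Also by \eqref{mv}, both $\mathsf V_4$ and the one-pointed vertex equal $\hA(a)$. Localization gives
$$\frac{\ZG(\mathsf d(p_0))}{\ZG(1)}=-\frac{\epsilon_5}{\hA(a)^2}\cdot\frac{-a^2}{\epsilon_4+w}=-[a]^2 .$$
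Hence $\nu(f)=0$ at these weights, and Lemma \ref{detect} gives $f=0$. The calculation for $\bar{\mathsf f}$ and $\bar{\mathsf d}$ is identical and gives $\bar f=0$. This is a contradiction. \qed

\section{Proofs of Main Theorems}\label{last}

\subsection{Proof of Theorem \ref{general}}

Let $\alpha_1,\dots,\alpha_r$ be even classes with $\alpha_i\alpha_j=0$ for $i\ne j$. Take the part of \eqref{rule} which is multilinear in them. Terms of $\hK$ of order at least $2$ in $x'$ do not contribute, so
\begin{equation}\label{disjoint}
\ZP\Big(\prod\tau_{j_i}(\alpha_i)\Big)=\ZG\Big(\prod\hK_{j_i}(\alpha_i)\Big).
\end{equation}
Take $\alpha_i=\ch(V_i)\td(X)$ and sum over the $j_i$. The theorem follows from \eqref{grr} and Theorem \ref{taut}. \qed

\subsection{Cap and tube invariants}\label{cap}

We return to $\An$-bundles over a curve of genus $h$ with $k$ marked points. By deformation invariance, both theories depend only on the degrees $d=(d_1,d_2,d_4,d_5)$ of the $M_i$. The integrals of section \ref{defs} make sense for every $d$. The hypothesis of Theorem \ref{main} is
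\begin{equation}\label{level}
d_1+d_2+d_4+d_5=2h-2+k .
\end{equation}

Both theories satisfy a gluing formula when $C$ degenerates. For the virtual classes this is proven in \cite{Li,LW}. For the integrands, use the normalization sequence at a double fiber. It shows that $\mathsf A$ restricts to the product of the classes $\mathsf A$ of the two sides, divided by a fixed invertible class on $\mathrm{Hilb}_m(\An)$. Similarly, the inverse Euler class restricts to the product for the two sides, times $\epsilon_4\epsilon_5$ for each node. So each theory is glued by a fixed nondegenerate tensor.

The \emph{tube}, with $h=0$, $k=2$ and $d=0$, is a bilinear form on relative conditions. It is nondegenerate, because its lowest term at $s=0$ is the usual pairing up to normalization. Gluing two tubes gives a tube. Hence in each theory the gluing tensor is the inverse of the tube.

Following \cite{MO,PP}, we now trade relative conditions for descendents. Let $\iota$ be the inclusion of a fiber outside $D$. Let $\mathcal D$ be the completed polynomial algebra on the descendents $\tau_j(\iota_*\gamma)$. On the fiber, $c_i$ and $\ell$ restrict to classes independent of $C$ and $d$. So
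$$\tau_j(\iota_*\gamma)\mapsto\hK_j(\iota_*\gamma)$$
defines an algebra endomorphism $f\mapsto\widehat f$ of $\mathcal D$ which depends only on $n$. By Theorem \ref{taut}, it sends $\ch\mathcal T(V)$ to $\mathsf D(V)$ for every $V$ pushed forward from a fiber.

For $h=k=0$ the threefold is toric. The fixed loci of the fiberwise torus are compact, so \eqref{desc} specializes to this subtorus. Products of fiber classes then vanish, and \eqref{disjoint} gives
\begin{equation}\label{closed}
\ZP(f)=\ZG(\widehat f)\qquad\text{for }f\in\mathcal D,\quad h=k=0,\quad\textstyle\sum d_i=-2 .
\end{equation}

The \emph{cap} has $h=0$, $k=1$ and $d=(0,0,0,-1)$. Gluing in a cap with insertion $f$ imposes a relative condition, which we denote by $\mathsf c_{\mathrm P}(f)$ or $\mathsf c_{\mathrm{GW}}(f)$. For homogeneous $f$, the lowest terms are the cohomological caps of $\An\times\PP$. We use three facts about the latter from \cite{PP}, where they underlie the proof of Theorem 6.
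\begin{enumerate}
\item The stable pairs caps are rational in $q$ in each curve class.
\item They span the relative conditions over $\CC(t_1,t_2,q)[[s_1,\dots,s_n]]$. At $s=0$ this reduces to the case of $\CC^2$; compare \cite[\S3.4]{MO}.
\item They agree with the Gromov-Witten caps under $\mathsf K$ and $\vec\mu\mapsto(-iu)^{l(\mu)}\vec\mu$. The remaining powers of $-iu$ in \cite{PP} are supplied by \eqref{euler}.
\end{enumerate}
By the first two facts, we can choose homogeneous $f_{\vec\mu}\in\mathcal D$, with coefficients in that ring, whose cohomological cap is $\vec\mu$. Define
$$\vec\mu^{\,\mathrm P}=\mathsf c_{\mathrm P}(f_{\vec\mu}),\qquad\vec\mu^{\,\mathrm{GW}}=\mathsf c_{\mathrm{GW}}(\widehat f_{\vec\mu}).$$
The lowest part of $\hK$ is $\mathsf K$. So, by the third fact, these elements have the leading terms stated in Theorem \ref{main}. In particular they are bases.

\subsection{Proof of Theorem \ref{main}}

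We show that, under \eqref{level}, every $f\in\mathcal D$ satisfies
\begin{equation}\label{final}
\ZP(f\,|\,\vec\mu_1^{\,\mathrm P},\dots,\vec\mu_k^{\,\mathrm P})=\ZG(\widehat f\,|\,\vec\mu_1^{\,\mathrm{GW}},\dots,\vec\mu_k^{\,\mathrm{GW}}).
\end{equation}

First let $h=0$. Gluing in the $k$ caps turns the left side into the absolute invariant with insertion $f\prod f_{\vec\mu_i}$ and with $\sum d_i=-2$. It turns the right side into the absolute invariant with insertion $\widehat f\prod\widehat f_{\vec\mu_i}$. Since $f\mapsto\widehat f$ is multiplicative, these agree by \eqref{closed}.

The tube satisfies \eqref{level}. Hence the two tubes have the same matrix in our bases, and so do the two gluing tensors. In each degree and curve class, the entries are rational in $q$.

For $h>0$, degenerate $C$ to two rational curves meeting at $h+1$ points. Distribute the degrees so that \eqref{level} holds on both components, with the nodes counted as marked points. The two gluing formulas then agree term by term. This proves \eqref{final}. Taking $f=\prod\ch\mathcal T(V_i)$ gives the theorem. \qed

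\end{document}
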